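\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ii}{{\rm i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bq}{{\bf q}}
\newcommand{\bx}{{\bf x}}
\newcommand{\tx}{\widetilde{\bf x}}
\newcommand{\bK}{{\bf K}}
\newcommand{\bL}{{\bf L}}
\newcommand{\ico}{\Phi_{\rm ico}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\vs}{\vspace{2mm}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\title[Quantum dilogarithms on the real line]{Quantum dilogarithms on the real line and an exceptional quantization of cluster varieties}
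\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the Fock--Goncharov quantization of cluster varieties, the unitary operator for a mutation is built from Faddeev's quantum dilogarithm, and the consistency of the construction rests on the pentagon identity for that function. We determine which functions can play this role. Let $\varphi$ be a measurable function of modulus one on $\R$ that satisfies the pentagon identity up to a phase and has a limit at one end of the line; a weaker condition suffices. We prove that, up to a constant factor and a reflection, $\varphi$ is constant, or one of Faddeev's functions, or a single exceptional function $\ico$. The poles of $\ico$ are counted by the invariants of the binary icosahedral group, and it obeys three difference equations instead of two. It yields a new unitary representation of the saturated cluster modular groupoid of every skew-symmetric exchange matrix, and in particular of the mapping class groups of punctured surfaces.
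\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

A cluster variety is glued from algebraic tori, one for each seed, along birational maps called mutations. To quantize it, Fock and Goncharov \cite{FG09} attach a Hilbert space to each seed and a unitary intertwiner $\bK_k$ to each mutation $\mu_k$. The intertwiner is a linear change of variables, followed by the values of one special function on two commuting self-adjoint operators. That function is Faddeev's quantum dilogarithm \cite{F95} \cite{FK94},
\begin{equation}
\label{eq:Faddeev}
\Phi_b(x)=\exp\int_{\R+\ii0}\frac{e^{-2\ii xs}}{4\sinh(bs)\sinh(b^{-1}s)}\,\frac{ds}{s}.
\end{equation}
It has modulus one on the real line when $b>0$ or $|b|=1$, and $\hbar=b^2$ is the Planck constant.

\vs

The intertwiners have to respect the basic relations among mutations. For a skew-symmetric exchange matrix $\varepsilon$ these are:
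\begin{enumerate}
\item[(S1)] $\mu_k\mu_k={\rm Id}$;
\item[(S2)] $\mu_j\mu_i\mu_j\mu_i={\rm Id}$ if $\varepsilon_{ij}=0$, and $\mu_i\mu_j\mu_i\mu_j\mu_i=(i\,j)$ if $\varepsilon_{ij}=\pm1$.
\end{enumerate}
Fock and Goncharov proved that they do so up to phase constants, and H.~K.~Kim \cite{K16} showed that these constants equal $1$. The five-term relation in (S2) comes down to the \emph{pentagon identity}
\begin{equation}
\label{eq:pentagon_intro}
\varphi(\bp)\,\varphi(\bq)=\varphi(\bq)\,\varphi(\bp+\bq)\,\varphi(\bp),\qquad [\bp,\bq]=\tfrac1{2\pi\ii},
\end{equation}
which holds for $\varphi=\Phi_b$ by \cite{FKV01} \cite{W00} \cite{G08}. The same identity underlies quantum Teichm\"uller theory and the Teichm\"uller TQFT \cite{AK14a}.

\vs

Kim raises the possibility of other versions of the quantization, with other phase constants. Behind this lies a more basic question: how far do the relations (S1) and (S2) determine the theory? The usual derivation does not answer it. There one first fixes $\hbar$ and a quantum torus algebra, and these impose on $\varphi$ a difference equation from the start. The closest uniqueness theorem known to us, that of Woronowicz for the quantum exponential function \cite{W00}, likewise prescribes the commutation relation in advance. Andersen and Kashaev \cite{AK14b} took the opposite view, and defined a quantum dilogarithm on a self-dual locally compact abelian group by the pentagon identity and an inversion relation. Examples have been constructed on $\R\times\Z/N\Z$ \cite{AK14b} and over local fields \cite{GK23}, and Radchenko and Wheeler have recently developed a variant for finite groups \cite{RW26}. On $\R$ itself, we know of no classification and of no recorded example besides Faddeev's.

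\vs

The main result of this paper, Thm.~\ref{thm:main}, is such a classification. We assume that $\varphi$ is measurable, has modulus one, satisfies \eqref{eq:pentagon_intro} up to a phase, and is \emph{tame}, meaning nearly constant on arbitrarily long intervals. Tameness holds if $\varphi$ has a limit at $-\infty$, that is, if the intertwiner reduces to its linear part in the tropical limit. No continuity, analyticity or difference equation is assumed, and no value of $\hbar$ is given. We find that Faddeev's family does not exhaust the non-constant solutions. Up to a constant factor and $x\mapsto -x$, there is exactly one more:
\begin{equation}
\label{eq:ico_integral}
\ico(x)=\exp\int_{\R+\ii0}\frac{e^{-2\ii xs}\,\cosh(30\,\omega s)}{2\sinh(12\,\omega s)\sinh(20\,\omega s)}\,\frac{ds}{s},\qquad \omega=\frac1{\sqrt{120}}.
\end{equation}
The numbers $120$, $12$, $20$, $30$ are the order of the binary icosahedral group and the degrees of its basic invariants. The poles of $\Phi_b$ are indexed by the monomials on $\C^2$, and those of $\ico$ by a basis of the functions on the $E_8$ singularity $X^5+Y^3+Z^2=0$. Where $\Phi_b$ satisfies two difference equations, with steps $b$ and $b^{-1}$, the function $\ico$ satisfies three, with steps $12\omega$, $20\omega$ and $30\omega$.

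\vs

For cluster varieties this has two consequences (Thm.~\ref{thm:intertwiners}). First, $\ico$ gives a new quantization: a genuine unitary representation of the saturated cluster modular groupoid of every skew-symmetric seed. As in \cite{FG09} \cite{K16}, this includes representations of the mapping class groups of punctured surfaces. Second, there is no further quantization of the Fock--Goncharov shape built from a tame function. In particular the quantum torus and its modular double need not be postulated. They are forced by (S1) and (S2), apart from one case in which the modular double becomes a triple.

\vs

The pentagon identity for $\ico$ is proved in \S\ref{sec:existence} by comparing difference equations and applying Liouville's theorem. This method is standard for $\Phi_b$; see e.g.\ \cite{V05}. It works here because the greatest common divisor $2\omega$ of the three steps equals the width of the strip in which $\ico$ is regular. The pattern of poles of $\ico$ is the one expected of a one-loop determinant on the Poincar\'e homology sphere, so the function may be implicit in the physics literature on Seifert manifolds, such as \cite{CKW18}. We make no use of that interpretation.

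\vs

The classification occupies \S\ref{sec:regularity} and \S\ref{sec:classification}. The pentagon identity is a quadratic equation for the Fourier transform of $\varphi$. Wiener's lemma shows that this transform is a function away from the origin. A limit of the equation at large frequencies then shows that $\varphi$ is self-dual under the Fourier transform and holomorphic in a strip. Together with $|\varphi|=1$, self-duality expresses $\varphi-1$ linearly in terms of the positive function $|\varphi-1|^2$. Positivity forces the Laplace transform of $\varphi-1$ to have a pole, and the pentagon identity converts the first pole into a difference equation. If the step $\lambda$ of this equation fits inside the strip, then $\varphi=\Phi_\lambda$. Otherwise one is led to $4\sin^2(\pi/\lambda^2)=1$, and to $\ico$.

\section{Quantum dilogarithms and mutation intertwiners}

\subsection{The pentagon equation}

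Write $e(x)=e^{2\pi\ii x}$ and $G(x)=e^{\pi\ii x^2}$. On $L^2(\R)$ let $\bq=x$ and $\bp=\frac1{2\pi\ii}\frac{d}{dx}$. Then $e(u\bp)$ is translation by $u$, and
\[
e(z(\bp+\bq))=G(z)\,e(z\bq)\,e(z\bp),\qquad G(\bq)^{-1}\,\bp\,G(\bq)=\bp+\bq .
\]
Functions that agree almost everywhere are identified.

\begin{definition}[solutions; tameness]
A \emph{solution of the pentagon equation} is a measurable function $\varphi:\R\to{\rm U}(1)$ such that, for some constant $\sigma\in{\rm U}(1)$,
\begin{equation}
\label{eq:pentagon}
\varphi(\bq)^{-1}\,\varphi(\bp)\,\varphi(\bq)=\sigma\,\varphi(\bp+\bq)\,\varphi(\bp).
\end{equation}
A measurable function $\varphi:\R\to{\rm U}(1)$ is \emph{tame} if some sequence of translates $\varphi(\cdot+t_n)$ converges in $L^1_{\rm loc}$ to a constant.
\end{definition}

If $\varphi(x)$ is a solution, then so are $\varphi(-x)$ and its constant multiples.

\vs

The Fourier transform of a bounded function $f$ is the tempered distribution $\wh f$ with $f(x)=\int\wh f(u)e(ux)\,du$. We write $m(D)f$ for the distribution with Fourier transform $m\wh f$. For $h\in L^1$ put $\check h(z)=\int h(x)e(zx)\,dx$, and let $A=\{\check h:h\in L^1\}$ be the Wiener algebra. The formula $\langle\wh f,\check h\rangle=\int fh$ defines $\wh f$ on $A$, so $\wh f$ can be multiplied by functions that are locally in $A$. We use three classical facts \cite{Ka04}. The reciprocal of a nowhere vanishing function that is locally in $A$ is locally in $A$ (Wiener's lemma). The weak$^*$ closed span of the translates of $f$ contains $e(ux)$ for every $u\in\supp\wh f$. If $\supp\wh f$ lies in a discrete subgroup, then $f$ is periodic.

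\vs

Let $F$ be a Schwartz function on $\R^2$, and let $T$ be the trace class operator with kernel $T(x+u,x)=F(x,u)$. For bounded $f,g$ and $|\varphi|=1$, the formulas above give
\begin{align}
\label{eq:trace1}
\Tr\big(\varphi(\bq)^{-1}f(\bp)\varphi(\bq)\,T\big)&=\Big\langle \wh f(u),\ \int\frac{\varphi(x+u)}{\varphi(x)}F(x,u)\,dx\Big\rangle,\\
\label{eq:trace2}
\Tr\big(f(\bp+\bq)\,g(\bp)\,T\big)&=\Big\langle \wh f(z)\otimes\wh g(v),\ G(z)\int e(zx)F(x,z+v)\,dx\Big\rangle .
\end{align}
The test function in \eqref{eq:trace1} lies in $A$, because it equals $\Tr(e(u\bp)X)$ for the trace class operator $X=\varphi(\bq)T\varphi(\bq)^{-1}$. The test function in \eqref{eq:trace2} is a Schwartz function of $(z,v)$, and every Schwartz function arises in this way.

\subsection{Faddeev's quantum dilogarithm}

For $\re b>0$, formula \eqref{eq:Faddeev} defines $\Phi_b=\Phi_{1/b}$ in the strip $|\im x|<\frac12\re(b+b^{-1})$. The function $\Phi^\hbar$ of \cite{FG09} \cite{K16} is given by $\Phi^\hbar(2\pi bx)=\Phi_b(x)^{-1}$ with $\hbar=b^2$.

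\begin{proposition}[see {\cite{FKV01}, \cite[Appendix A]{AK14a}}]
\label{prop:Faddeev}
The function $\Phi_b$ is meromorphic on $\C$ and has the following properties.
\begin{enumerate}
\item[\rm(1)] For $\lambda=b^{\pm1}$, the function $\varphi=\Phi_b$ satisfies the difference equation
\begin{equation}
\label{eq:difference}
\varphi(x-\ii\lambda/2)=(1+e^{2\pi\lambda x})\,\varphi(x+\ii\lambda/2).
\end{equation}
\item[\rm(2)] Its poles are the points $\ii(m+\frac12)b+\ii(n+\frac12)b^{-1}$ with $m,n\in\Z_{\ge0}$, counted with multiplicity. Its zeros are the negatives of the poles.
\item[\rm(3)] $\Phi_b(x)\Phi_b(-x)=e^{\pi\ii(b^2+b^{-2})/12}\,G(x)$ and $\ol{\Phi_b(\bar x)}=\Phi_{\bar b}(x)^{-1}$.
\item[\rm(4)] For some $\delta>0$, $\Phi_b(x)=1+O(e^{\delta\re x})$ as $\re x\to-\infty$, uniformly in horizontal strips.
\item[\rm(5)] If $b>0$ or $|b|=1$, then $\Phi_b$ is a solution of \eqref{eq:pentagon} with $\sigma=1$.
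\end{enumerate}
\end{proposition}

For real $b>1$ we use the abbreviations
\begin{equation}
\label{eq:Theta}
w=e^{2\pi x/b},\qquad \zeta=e^{\pi\ii/b^2},\qquad \Theta_b(w)=\frac{1+\zeta^{-1}w}{1+\zeta w}.
\end{equation}
Moving the contour in \eqref{eq:Faddeev} past the pole $s=\pi\ii/b$ refines (4) to
\begin{equation}
\label{eq:first_term}
\Phi_b(x)=1+\frac{w}{\zeta^{-1}-\zeta}+o(w)\qquad(x\to-\infty).
\end{equation}

\subsection{The icosahedral quantum dilogarithm}

Let $\omega=1/\sqrt{120}$ and $b=\sqrt{6/5}$. Then $b=12\omega$, $b^{-1}=10\omega$ and $\zeta=e^{5\pi\ii/6}$.

\begin{definition}
For this value of $b$, the \emph{icosahedral quantum dilogarithm} is
\begin{equation}
\label{eq:ico}
\ico(x)=\Phi_b(x)\,\Theta_b(w)=\frac{\Phi_b(x+\ii/b)\,\Phi_b(x-\ii/b)}{\Phi_b(x)}.
\end{equation}
\end{definition}

The two expressions agree by \eqref{eq:difference}. The second one gives \eqref{eq:ico_integral}, since $2\cosh2y-1=\cosh3y/\cosh y$.

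\begin{lemma}[basic properties]
\label{lem:ico}
The function $\Phi=\ico$ has the following properties.
\begin{enumerate}
\item[\rm(1)] It satisfies \eqref{eq:difference} for $\lambda=12\omega$, $20\omega$ and $30\omega$.
\item[\rm(2)] Its poles are at the points $\ii\omega(1+d)$, with multiplicity the coefficient of $t^d$ in
\[
\frac{1+t^{30}}{(1-t^{12})(1-t^{20})}.
\]
Its zeros are the negatives of the poles.
\item[\rm(3)] $\Phi(x)\Phi(-x)=e^{181\pi\ii/360}\,G(x)$ and $\ol{\Phi(\bar x)}=\Phi(x)^{-1}$.
\item[\rm(4)] It satisfies the estimate of Prop.~\ref{prop:Faddeev}(4).
\end{enumerate}
\end{lemma}

\begin{proof}
The case $\lambda=b$ of (1) holds because $w$ has period $\ii b$. Next,
\[
\frac{\Phi(x-\ii/2b)}{\Phi(x+\ii/2b)}=R(w):=\frac{(1+\zeta^2w)(1+\zeta^{-2}w)}{1+w}.
\]
Since $\zeta^3=\ii$ and $\zeta^4$ is a primitive cube root of unity,
\begin{align*}
R(\zeta w)R(\zeta^{-1}w)&=(1+\zeta^3w)(1+\zeta^{-3}w)=1+w^2,\\
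R(\zeta^2w)R(w)R(\zeta^{-2}w)&=(1+\zeta^4w)(1+w)(1+\zeta^{-4}w)=1+w^3 .
\end{align*}
These are the cases $\lambda=2/b$ and $\lambda=3/b$.

Record a pole at $\ii\omega m$ as $t^m$. By \eqref{eq:ico}, the divisor of $\Phi$ in the upper half-plane is
\[
\frac{t^{11}\,(t^{-10}+t^{10}-1)}{(1-t^{12})(1-t^{10})}=\frac{t\,(1+t^{30})}{(1-t^{12})(1-t^{20})},
\]
and the divisor in the lower half-plane is opposite to it. This is (2). Parts (3) and (4) follow from Prop.~\ref{prop:Faddeev} and the identity $\Theta_b(w)\Theta_b(w^{-1})=\zeta^{-2}$.
\end{proof}

The series in (2) is the Molien series of the binary icosahedral group. Note that $\ico$ is not one of Faddeev's functions. Indeed, if $\Phi_{b'}$ has its lowest pole at $\ii\omega$, then $b'$ is not real, and $\Phi_{b'}$ has poles off the imaginary axis.

\subsection{Construction of intertwiners, and the main theorems}

\begin{theorem}[main theorem]
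\label{thm:main}
\begin{enumerate}
\item[\rm(1)] The function $\ico$ is a solution of the pentagon equation with $\sigma=1$.
\item[\rm(2)] Every non-constant tame solution of the pentagon equation has the form $\sigma^{-1}\Phi(\pm x)$, where either $\Phi=\Phi_b$ with $b>0$, or $\Phi=\Phi_b$ with $|b|=1$ and $\re b>0$, or $\Phi=\ico$.
\end{enumerate}
\end{theorem}

To state the consequence for cluster varieties, we recall the intertwiners in the form used in \cite[\S3]{K16}, with the variables rescaled so that $\hbar$ does not appear. A seed with skew-symmetric $n\times n$ exchange matrix $\varepsilon$ is assigned the space $L^2(\R^n,da_1\cdots da_n)$ and the self-adjoint operators
\[
\bx_k=\frac{\ii}{4\pi}\frac{\partial}{\partial a_k}-\sum_j\varepsilon_{kj}a_j,\qquad
\tx_k=\frac{\ii}{4\pi}\frac{\partial}{\partial a_k}+\sum_j\varepsilon_{kj}a_j .
\]
They satisfy the Weyl form of the relations $[\bx_j,\bx_i]=[\tx_i,\tx_j]=\varepsilon_{ij}/2\pi\ii$ and $[\bx_i,\tx_j]=0$. Let $\bL_k^{\pm}$ be the unitary operator given by the substitution $a_k\mapsto-a_k+\sum_j[\mp\varepsilon_{kj}]_+a_j$, where $[t]_+=\max(t,0)$. For any measurable $\varphi:\R\to{\rm U}(1)$ define
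\begin{equation}
\label{eq:K}
\bK^\varphi_k=\varphi(\bx_k)^{-1}\,\varphi(\tx_k)\,\bL^+_k .
\end{equation}
This is regarded as a map from the space of the mutated seed to that of the original seed. Relabelings act by permuting the variables $a_j$. For $\varphi=\Phi_b$, formula \eqref{eq:K} is the Fock--Goncharov intertwiner with $\hbar=b^2$.

\begin{theorem}[classification of the intertwiners]
\label{thm:intertwiners}
\begin{enumerate}
\item[\rm(1)] Let $\varphi$ be one of the functions listed in Thm.~\ref{thm:main}(2), for instance $\ico$. For every skew-symmetric exchange matrix, the operators $\bK^\varphi_k$ satisfy {\rm(S1)} and {\rm(S2)} with all phase constants equal to $1$. So they define a unitary representation of the saturated cluster modular groupoid.
\item[\rm(2)] Conversely, let $\varphi$ be tame, and suppose that the operators $\bK^\varphi_k$ satisfy {\rm(S1)} and {\rm(S2)} up to constants on a mutation class in which some entry $\varepsilon_{ij}$ equals $1$. Then $\varphi$ is one of the functions listed in Thm.~\ref{thm:main}(2).
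\end{enumerate}
\end{theorem}

\section{The pentagon identity for the icosahedral function}
\label{sec:existence}

In this section $\Phi=\ico$, and $\lambda$ denotes any of $12\omega$, $20\omega$, $30\omega$. Put
\[
\Psi(u)=C_+\,G(u)^{-1}\,\Phi(\ii\omega-u).
\]
All poles of $\Psi$ lie on the ray $-\ii\R_{\ge0}$. The pole at $0$ is simple and the next one is at $-12\ii\omega$. We fix the constant $C_+$ so that the residue at $0$ is $\ii/2\pi$. By Lem.~\ref{lem:ico}(3) and (4), there is a constant $C_-\ne0$ such that
\begin{equation}
\label{eq:Psi_asymptotics}
\Psi(u)\sim C_+G(u)^{-1}\quad(\re u\to+\infty),\qquad \Psi(u)\sim C_-e^{2\pi\omega u}\quad(\re u\to-\infty),
\end{equation}
with exponentially small relative errors, uniformly in horizontal strips. The three values of $2\omega\lambda-\lambda^2$ are the odd integers $-1,-3,-7$. Therefore \eqref{eq:difference} gives
\begin{equation}
\label{eq:Psi_difference}
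\Psi(u+\ii\lambda)=e^{\pi\ii\lambda^2}\,(e^{2\pi\lambda u}-1)\,\Psi(u).
\end{equation}

\subsection{Two integral identities}

\begin{proposition}[five-term integral]
\label{prop:five_term}
Let $\re u\neq0$ and $-\omega<\im x<\omega-\im u$. Let $\mathcal C$ be a contour from $-\infty$ to $+\infty$, horizontal at both ends, which passes above the ray $-\ii\R_{\ge0}$ and below the ray $u+\ii\R_{\ge0}$. Then
\begin{equation}
\label{eq:five_term}
\int_{\mathcal C}G(z)\,\Psi(z)\,\Psi(u-z)\,e(zx)\,dz=\Psi(u)\,\frac{\Phi(x+u)}{\Phi(x)} .
\end{equation}
\end{proposition}

\begin{proof}
Put $f(z)=G(z)\Psi(z)\Psi(u-z)$ and call the integral $I(x)$. By \eqref{eq:Psi_asymptotics}, $f(z)$ is asymptotic to a multiple of $e^{-2\pi\omega z}$ at the right end of $\mathcal C$, and to a multiple of $e^{2\pi\omega z}e(uz)$ at the left end. So the integral converges in the stated domain, and is holomorphic there in $(u,x)$. Since the errors are exponentially small, $I$ continues meromorphically to a slightly wider strip, with at most simple poles at $x=-\ii\omega$ and $x=\ii\omega-u$. By analytic continuation in $u$, we may assume that $\im u=-3$. Note that $3>30\omega$.

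\vs

\emph{Periodicity.} By \eqref{eq:Psi_difference}, the function $g(z)=G(z+\ii\lambda)\Psi(z+\ii\lambda)\Psi(u-z)$ satisfies
\[
g(z)=(1-e^{-2\pi\lambda z})f(z),\qquad g(z-\ii\lambda)=e^{\pi\ii\lambda^2}(e^{2\pi\lambda(u-z)}-1)f(z).
\]
It has no pole between $\mathcal C$ and $\mathcal C-\ii\lambda$. Suppose that $x$ and $x+\ii\lambda$ lie in the strip, and integrate $g(z)e(zx)$ over these two contours. We get
\[
I(x)-I(x+\ii\lambda)=e^{2\pi\lambda(x+\ii\lambda/2)}\big(e^{2\pi\lambda u}I(x+\ii\lambda)-I(x)\big).
\]
By \eqref{eq:difference}, $\Phi(x+u)/\Phi(x)$ satisfies the same equation. Hence $\rho(x)=I(x)\Phi(x)/\Phi(x+u)$ extends to a meromorphic function on $\C$ with periods $12\ii\omega$, $20\ii\omega$ and $30\ii\omega$. It therefore has period $2\ii\omega$.

\vs

\emph{Absence of poles.} The poles of $\rho$ can only lie on the two distinct lines $\re x=0$ and $\re(x+u)=0$. On the first line, $\rho$ is regular for $-\omega\le\im x<\omega$, because the zero of $\Phi(x)$ at $-\ii\omega$ cancels the possible pole of $I$. On the second line, $\rho$ is regular for $-\omega<\im(x+u)\le\omega$, because the pole of $\Phi(x+u)$ at $x=\ii\omega-u$ does the same. Each of these segments is a full period. So $\rho$ is entire.

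\vs

\emph{Growth.} Let $0\le\im x\le2\omega$. Move $\mathcal C$ across the pole $z=0$ into the half-plane $\im z\le-\omega$. This gives $I(x)=\Psi(u)+O(e^{2\pi\omega\re x})$ as $\re x\to-\infty$, and so $\rho(x)\to\Psi(u)$ in this limit. For $\re x\to+\infty$, take $\mathcal C$ inside $\im z\ge-3-\omega$. Then $I(x)=O(e^{2\pi(3+\omega)\re x})$, while $|\Phi(x+u)/\Phi(x)|$ is comparable to $e^{6\pi\re x}$. So $\rho(x)=O(e^{2\pi\omega\re x})$.

Thus $\rho$ is an entire function of $W=e^{\pi x/\omega}$, it equals $\Psi(u)$ at $W=0$, and it is $o(|W|)$ at infinity. It is therefore the constant $\Psi(u)$.
\end{proof}

\begin{lemma}[Fourier transform]
\label{lem:Fourier_ico}
One has $\wh\Phi(u)=\Psi(u+\ii0)$.
\end{lemma}

\begin{proof}
Fix $x$ with $-\omega<\im x<0$. Divide \eqref{eq:five_term} by $\Psi(u)$ and let $u\to-\infty$ along the real axis. Take for $\mathcal C$ the real line with small indentations of fixed size at $0$ and $u$. By \eqref{eq:Psi_asymptotics}, $\Psi(u-z)/\Psi(u)\to e^{-2\pi\omega z}$, and $|f(z)/\Psi(u)|$ is bounded on $\mathcal C$ by a constant times $\min(1,e^{-2\pi\omega\re z})$. Dominated convergence gives
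\[
\Phi(x)^{-1}=\int_{\R+\ii0}G(z)\Psi(z)e^{-2\pi\omega z}\,e(zx)\,dz .
\]
By Lem.~\ref{lem:ico}(3), the conjugate of $G(\bar z)\Psi(\bar z)e^{-2\pi\omega\bar z}$ is a constant multiple of $\Psi(-z)$. So, taking conjugates, we obtain
\[
\Phi(x)=C\int_{\R+\ii0}\Psi(v)\,e(vx)\,dv\qquad(0<\im x<\omega)
\]
for some constant $C$. As $\re x\to-\infty$ the integral tends to $1$, by the residue at $v=0$. Hence $C=1$. Finally let $\im x\to0$; then $\Phi(x)$ converges boundedly to its values on the real line.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(1)}

Let $\alpha,\beta$ be translates of $e^{-\pi x^2}$, and take $F(x,u)=\alpha(x+u)\beta(x)$ in \eqref{eq:trace1} and \eqref{eq:trace2}, with $\varphi=f=g=\Phi$. The two traces are then matrix coefficients of the two sides of \eqref{eq:pentagon} between $\alpha$ and $\beta$. Such vectors span a dense subspace, so it suffices to show that the traces agree.

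Put $\eta=\omega/4$. Both test functions are holomorphic, with Gaussian decay, when the imaginary parts of their arguments are less than $\omega$ in absolute value. By Lem.~\ref{lem:Fourier_ico}, the two traces are
\begin{align*}
&\int_{\im u=2\eta}\int_\R\Psi(u)\frac{\Phi(x+u)}{\Phi(x)}\,\alpha(x+u)\beta(x)\,dx\,du,\\
&\int_{\im z=\eta}\int_{\im v=\eta}\int_\R G(z)\Psi(z)\Psi(v)\,e(zx)\,\alpha(x+z+v)\beta(x)\,dx\,dv\,dz .
\end{align*}
Substitute $u=z+v$ in the second one. By \eqref{eq:Psi_asymptotics}, $|G(z)\Psi(z)\Psi(u-z)|\le Ce^{C|u|}e^{-\pi\omega|z|}$ on these contours, so the triple integral converges absolutely. Integrating over $z$ first, with the help of \eqref{eq:five_term}, yields the first integral. \qed

\section{Regularity of solutions}
\label{sec:regularity}

Throughout this section and the next, $\varphi$ is a non-constant tame solution of \eqref{eq:pentagon}. The letter $C$ denotes constants that may change from line to line.

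\subsection{Normalization and the inversion relation}

\begin{lemma}[limit at one end]
\label{lem:normalization}
After multiplying $\varphi$ by a constant, and possibly replacing $x$ by $-x$, we have $\sigma=1$ and
\begin{equation}
\label{eq:limit}
\varphi(\cdot+t)\to1\quad\text{in }L^1_{\rm loc}\text{ as }t\to-\infty .
\end{equation}
\end{lemma}

\begin{proof}
Since $\varphi$ is not constant, the sequence $t_n$ in the definition of tameness is unbounded. So we may assume that $t_n<0$, $t_n\to-\infty$ and $\varphi(\cdot+t_n)\to1$. Conjugating \eqref{eq:pentagon} by Weyl operators gives, for all real $s$ and $t$,
\begin{equation}
\label{eq:shifted}
\varphi(\bq+t)^{-1}\varphi(\bp+s)\varphi(\bq+t)=\sigma\,\varphi(\bp+\bq+s+t)\,\varphi(\bp+s).
\end{equation}
Take $s=0$ and $t=t_n$, and pass to the strong limit. This gives $\sigma=1$.

Let $0<\delta<1$, and let $B$ be the non-empty set of all $s$ with $\int_{-1}^1|\varphi(x+s)-1|\,dx\le\delta$. We claim that $B+t_n+[-1,1]\subset B$ for some $n$. If not, there are $s_n\in B$ with
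\[
\int_{-2}^2|\varphi(x+s_n+t_n)-1|\,dx>\delta .
\]
Along a subsequence, $\varphi(\cdot+s_n)$ and $\varphi(\cdot+s_n+t_n)$ have weak$^*$ limits $\chi$ and $\chi'$, and $\chi\ne0$ because $s_n\in B$. Put $(s,t)=(s_n,t_n)$ in \eqref{eq:shifted}. The left side converges weakly to $\chi(\bp)$. By \eqref{eq:trace2}, the right side converges weakly to $\chi'(\bp+\bq)\chi(\bp)$. Using \eqref{eq:trace2} again we get $\wh{(\chi'-1)}\otimes\wh\chi=0$, so $\chi'=1$. But functions of modulus one that converge weak$^*$ to $1$ converge in $L^1_{\rm loc}$. This contradiction proves the claim.

It follows that $B$ contains $s+kt_n+[-k,k]$ for every $s\in B$ and $k\ge1$. These intervals cover a left half-line. As $\delta$ was arbitrary, \eqref{eq:limit} follows.
\end{proof}

From now on $\varphi$ is normalized as in this lemma. In particular it is not periodic. We put $\psi=\wh\varphi$.

\begin{lemma}[inversion relation]
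\label{lem:inversion}
There is a constant $\kappa\in{\rm U}(1)$ with $\varphi(x)\varphi(-x)=\kappa\,G(x)$.
\end{lemma}

\begin{proof}
Compose the transposition of operators with conjugation by the reflection $x\mapsto-x$ and then by $G(\bq)^{-1}$. The result is a linear map that reverses products, sends $\bq$ to $-\bq$, and exchanges $\bp$ and $\bp+\bq$. It fixes the right side of \eqref{eq:pentagon}, so it fixes the left side:
\[
\varphi(-\bq)\,\varphi(\bp+\bq)\,\varphi(-\bq)^{-1}=\varphi(\bq)^{-1}\varphi(\bp)\varphi(\bq).
\]
Let $\theta(x)=\varphi(x)\varphi(-x)/G(x)$. Since $\varphi(\bp+\bq)=G(\bq)^{-1}\varphi(\bp)G(\bq)$, the last equation says that $\theta(\bq)$ commutes with $\varphi(\bp)$. Conjugating by $e(s\bq)$, we see that it commutes with all translates of $\varphi(\bp)$, and hence with $e(u\bp)$ for all $u\in\supp\psi$. So the closed group of periods of $\theta$ contains $\supp\psi$. As $\varphi$ is not periodic, this group is $\R$.
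\end{proof}

Together with \eqref{eq:limit}, the lemma shows that
\begin{equation}
\label{eq:chirp}
G(t)^{-1}e(-tx)\,\varphi(x+t)\to\kappa\,G(x)\quad\text{in }L^1_{\rm loc}\text{ as }t\to+\infty .
\end{equation}
Consequently $\varphi(\cdot+t)\to0$ weak$^*$ as $t\to+\infty$. Also $\supp\psi$ is unbounded above, since otherwise the left side of \eqref{eq:chirp} would tend weak$^*$ to $0$.

\subsection{The Fourier transform is a function}

For $u\in\R$ and $h\in L^1$ put
\[
r_u(x)=\frac{\varphi(x+u)}{\varphi(x)},\qquad a_h(u)=\int r_u(x)h(x)\,dx=\langle\wh{r_u},\check h\rangle .
\]
The function $a_h$ is continuous, and by \eqref{eq:limit},
\begin{equation}
\label{eq:a_limit}
a_h(u)\to\int\bar\varphi h\qquad(u\to-\infty),
\end{equation}
uniformly for $h$ in compact subsets of $L^1$.

Let $h$ be a Schwartz function, and let $K_h$ be the Schwartz function with $\wh{K_h}=G\check h$. Take $F(x,u)$ in \eqref{eq:trace1} and \eqref{eq:trace2} to be $h(x)$ times a test function of $u$. We find that $a_h$ is locally in $A$, and that the pentagon equation implies
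\begin{equation}
\label{eq:basic}
a_h\,\psi=\psi*(G\check h\psi)=\big(\varphi\cdot(K_h*\varphi)\big)^{\wedge}.
\end{equation}

\begin{lemma}
\label{lem:bands}
\begin{enumerate}
\item[\rm(1)] For $u\ne0$, the set $\supp\wh{r_u}$ is unbounded.
\item[\rm(2)] Let $0<\delta<1$. For all large $M$, the set $J=\{u:\delta\le|u|\le M\}$ has the following property: for each $u\in J$ there is $z\in\supp\wh{r_u}$ such that $z$ and $u-z$ lie in the interior of $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise $r_u$ is an entire function of exponential type with $r_u(x)\ol{r_u(\bar x)}=1$. It then has no zeros, so it is a constant times an exponential. By \eqref{eq:limit}, $r_u=1$, which is impossible because $\varphi$ is not periodic.

(2) The support of $\wh{\bar\varphi}$ is unbounded below. So we can choose $M_1$ and $h_0$ with $\check h_0\in C_c^\infty((-M_1,-2))$ and $\int\bar\varphi h_0\ne0$. By \eqref{eq:a_limit}, there is $M_0>M_1+1$ such that $\supp\wh{r_u}$ meets $(-M_1,-2)$ for all $u\le-M_0$. Since $r_{-u}(x+u)=\ol{r_u(x)}$, we have $\supp\wh{r_{-u}}=-\supp\wh{r_u}$. This settles the range $M_0\le|u|\le M$.

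For $\delta\le|u|\le M_0$, part (1) gives $z\in\supp\wh{r_u}$ with $|z|>M_0+1$. The condition that $\supp\wh{r_u}$ meet a given open set is open in $u$. So by compactness we may take $|z|<M_2$, with $M_2$ independent of $u$. Any $M>M_0+M_2$ then works.
\end{proof}

\begin{proposition}
\label{prop:continuous}
On $\R\setminus\{0\}$ the distribution $\psi$ is locally in $A$ and vanishes nowhere. For $u\ne0$,
\begin{equation}
\label{eq:pointwise}
\psi(u)\,\wh{r_u}(z)=G(z)\,\psi(z)\,\psi(u-z)\qquad\text{on }\R\setminus\{0,u\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $J$ be as in Lem.~\ref{lem:bands}(2). We can cover $J$ by finitely many open intervals $U_j\not\ni0$, and choose $h_j$ with $\check h_j\in C_c^\infty$, so that $a_{h_j}$ does not vanish on $U_j$ and both $\supp\check h_j$ and $U_j-\supp\check h_j$ lie in $J$. Choose $\beta_j\in C_c^\infty(U_j)$ whose sum $\beta$ equals $1$ near $J$, and put $f=\beta(D)\varphi$. As $\beta(0)=0$, and the translates of $\varphi$ tend weak$^*$ to constants at both ends, $f$ is a continuous function vanishing at $\pm\infty$.

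On $U_j$, the right side of \eqref{eq:basic} for $h=h_j$ does not change when $\varphi$ is replaced by $f$. By Wiener's lemma, $\beta_j/a_{h_j}=\wh{k_j}$ for some $k_j\in L^1$. Multiplying \eqref{eq:basic} by $\wh{k_j}$ and summing over $j$ gives
\[
f=\sum_jk_j*\big(f\cdot(K_{h_j}*f)\big).
\]
The factors $K_{h_j}*f$ vanish at $\pm\infty$. Separating a large compact interval from its complement, we obtain $|f|\le f_0+k*|f|$, with $f_0,k\in L^1$ non-negative and $\|k\|_1\le\frac12$. Since $f$ is bounded, iteration shows that $f\in L^1$. Thus $\psi$ agrees near $J$ with an element of $A$. Here $\delta$ and $M$ are arbitrary, so $\psi$ is locally in $A$ on $\R\setminus\{0\}$. Now \eqref{eq:pointwise} is \eqref{eq:basic} for those $h$ with $\check h\in C_c^\infty(\R\setminus\{0,u\})$.

The set $S=\{u\ne0:\psi(u)\ne0\}$ is open and non-empty. By \eqref{eq:pointwise}, $S\cup\{0\}$ is closed under addition. Let $u\in S$. By \eqref{eq:pointwise} and Lem.~\ref{lem:bands}(1), there is $z$ with $|z|>|u|$ and $z,\,u-z\in S$. These two numbers have opposite signs. A subsemigroup of $\R$ containing intervals of both signs is all of $\R$, so $S=\R\setminus\{0\}$.
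\end{proof}

\subsection{Self-duality}

\begin{proposition}[self-duality]
\label{prop:duality}
There is a real number $c>0$ such that
\begin{equation}
\label{eq:duality}
\wh{\bar\varphi}(z)=\ol{\psi(-z)}=e^{-2\pi cz}\,G(z)\,\psi(z)\qquad(z\ne0).
\end{equation}
Moreover, $|\psi(t)|=e^{2\pi ct}|\psi(-t)|\to1$ as $t\to+\infty$.
\end{proposition}

\begin{proof}
Put $m_u(z)=\psi(u-z)/\psi(u)$. Let $h\in L^1$, with $\check h$ compactly supported in $\R\setminus\{0\}$. By \eqref{eq:pointwise} and approximation in $L^1$,
\begin{equation}
\label{eq:m}
a_h(u)=\int G(z)\psi(z)\,m_u(z)\,\check h(z)\,dz
\end{equation}
for all sufficiently negative $u$. Let $h_0$ be as in the proof of Lem.~\ref{lem:bands}, and put $g=G\psi\check h_0\in A$. For $s\le0$ define $h_s$ by $\check h_s(z)=g(z-s)/(G(z)\psi(z))$. By Wiener's lemma, $s\mapsto h_s$ is a continuous path in $L^1$. We have
\begin{equation}
\label{eq:cocycle_m}
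m_u(s+z)=m_u(s)\,m_{u-s}(z),
\end{equation}
so two applications of \eqref{eq:m} give $m_u(s)\,a_{h_0}(u-s)=a_{h_s}(u)$. By \eqref{eq:a_limit}, $m_u(s)$ therefore converges as $u\to-\infty$, locally uniformly in $s\le0$. By \eqref{eq:cocycle_m}, the limit is an exponential function, and the convergence extends to $s>0$. So for some $c\in\C$,
\begin{equation}
\label{eq:ratio}
\psi(u-z)/\psi(u)\to e^{-2\pi cz}\qquad(u\to-\infty),
\end{equation}
locally uniformly in $z\in\R$. Letting $u\to-\infty$ in \eqref{eq:m} now gives \eqref{eq:duality}. Applying \eqref{eq:duality} twice shows that $c$ is real.

Choose $h$ such that $\check h\ge0$ is smooth, non-zero, and supported near $0$, and let $t\to+\infty$. By \eqref{eq:ratio},
\[
\int\varphi(x)e(tx)h(x)\,dx=\int\psi(z-t)\check h(z)\,dz=\psi(-t)\Big(\int e^{2\pi cz}\check h(z)\,dz+o(1)\Big).
\]
The left side tends to $0$ by the Riemann--Lebesgue lemma, so $\psi(-t)\to0$. On the other hand, \eqref{eq:duality} and \eqref{eq:ratio} give
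\begin{align*}
G(t)^{-1}\!\int\varphi(x+t)e(-tx)h(x)\,dx&=G(t)^{-1}\!\int\psi(t+z)\,e(t(t+z))\,\check h(z)\,dz\\
&=e^{2\pi ct}\,\ol{\psi(-t)}\Big(\int G^{-1}\check h+o(1)\Big).
\end{align*}
By \eqref{eq:chirp}, the left side tends to $\kappa\int Gh=\kappa e^{\pi\ii/4}\int G^{-1}\check h$, which is not zero. Hence $e^{2\pi ct}|\psi(-t)|\to1$. Since $\psi(-t)\to0$, we conclude that $c>0$.
\end{proof}

\subsection{Analyticity}

\begin{proposition}
\label{prop:analytic}
The function $\varphi$ extends holomorphically to the strip $|\im x|<c$, and has no zeros there. It is $O(e^{C|x|})$ on each closed substrip, and $\varphi(x)\to1$ as $x\to-\infty$ along the real axis.
\end{proposition}

\begin{proof}
By \eqref{eq:pointwise} and Prop.~\ref{prop:duality}, $|\wh{r_u}(z)|\le Ce^{-2\pi c|z|}$ for $|z|\ge3$ and $1\le|u|\le2$. Since $|r_u|=1$ on $\R$, the low-frequency part of $r_u$ is entire and bounded on strips, uniformly in $u$. So for these $u$, the function $r_u$ is holomorphic in $|\im x|<c$ and uniformly bounded on closed substrips. The identity $r_{u+v}(x)=r_u(x+v)r_v(x)$ extends this to all real $u$, with a bound $C^{1+|u|}$. By Vitali's theorem the extension is continuous in $u$. For almost all real $x$,
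\begin{equation}
\label{eq:quotient}
\varphi(x)\int r_u(x)\,e^{-\pi u^2}du=\int\varphi(x+u)\,e^{-\pi u^2}du .
\end{equation}
Both integrals are holomorphic in the strip and bounded on closed substrips, and the one on the right tends to $1$ as $x\to-\infty$. So $\varphi$ is meromorphic in the strip.

As $\varphi(x+u)=r_u(x)\varphi(x)$ with $r_u$ holomorphic, the order of $\varphi$ at $x+u$ is at least its order at $x$, for every real $u$. So the order is constant on horizontal lines, and hence zero. The growth bound follows from $\varphi(t+\ii y)=r_t(\ii y)\varphi(\ii y)$. Finally, both integrals in \eqref{eq:quotient} have bounded derivatives on $\R$, and their moduli tend to $1$ at $-\infty$. So $\varphi'$ is bounded on a left half-line, and the convergence in \eqref{eq:limit} is locally uniform.
\end{proof}

\section{Classification of solutions}
\label{sec:classification}

Put $E=\varphi-1$ and $N=|E|^2$ on the real line. Since $|\varphi|=1$, we have $N=-E-\bar E$. So \eqref{eq:duality} gives
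\begin{equation}
\label{eq:Mordell}
L(u)\,\wh E(u)=-\wh N(u)\quad\text{on }\R\setminus\{0\},\qquad\text{where}\quad L(u)=1+e^{\pi\ii u^2-2\pi cu}.
\end{equation}
The zeros of the entire function $L$ are the points $u=-\ii\lambda$ with
\begin{equation}
\label{eq:zeros}
2c\lambda-\lambda^2\in2\Z+1 .
\end{equation}
Each such $\lambda$ is a non-zero real number or has real part $c$. In particular $L$ has no zero in some strip around the real axis. The only solutions of \eqref{eq:zeros} with $\re\lambda\ge2c$ are real, and the least of them is
\[
\lambda_*=c+\sqrt{c^2+1},\qquad\text{for which}\quad 2c=\lambda_*-\lambda_*^{-1}.
\]

\subsection{Exponential decay}

\begin{lemma}
\label{lem:decay}
The set of $\delta>0$ with $e^{-2\pi\delta x}E\in L^2(\R)$ is non-empty. If $\varrho\in(0,\infty]$ is its supremum, then $E(x)=O(e^{2\pi\delta x})$ on $\R$ for all $0<\delta<\varrho$.
\end{lemma}

\begin{proof}
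Let $M=1/L$. It is bounded on $\R$, and $M'$ is holomorphic and exponentially decaying in a strip $|\im u|\le\delta_0$. So $M(D)$ is bounded on $L^2$, and its kernel is $O(e^{-2\pi\delta_0|x|})$ for $|x|\ge1$. Let $\nu_n$ and $s_n$ be the $L^2$ norm and the supremum norm of $E$ on $[n,n+1]$. Then
\begin{equation}
\label{eq:local}
\|M(D)N\|_{L^2[n,n+1]}\le C\sum_me^{-2\pi\delta_0|n-m|}\,s_m\nu_m .
\end{equation}
By \eqref{eq:Mordell}, $E+M(D)N$ is a polynomial. Its local $L^2$ norms tend to $0$ at $-\infty$, so it vanishes. Thus the left side of \eqref{eq:local} is $\nu_n$.

Put $\delta=\delta_0/2$ and $\nu_n^*=\sup_me^{-2\pi\delta|n-m|}\nu_m$, which is finite. From \eqref{eq:local} we get
\[
\nu_n^*\le C\sup_me^{-2\pi\delta|n-m|}s_m\nu_m .
\]
Choose $m_0$ with $Cs_m\le\frac12$ for all $m\le m_0$. For $n\le m_0$ it follows that $\nu_n^*\le\max\big(\frac12\nu_n^*,\,C'e^{2\pi\delta n}\big)$ for a constant $C'$. Hence $\nu_n=O(e^{2\pi\delta n})$, which proves the first assertion.

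For the second, use the interpolation inequality $s_n\le C_k\,\nu_n^{1-1/2k}\,\|E\|_{H^k[n,n+1]}^{1/2k}$. By Prop.~\ref{prop:analytic} and Cauchy's estimates, the last norm is $O_k(e^{C|n|})$, with $C$ independent of $k$. Now take $k$ large.
\end{proof}

\subsection{The first pole}

Suppose that $f$ is bounded and is $O(e^{2\pi\delta x})$ at $-\infty$. Then $\wh f(u)=\int f(x)e(-ux)\,dx$ is holomorphic for $-\delta<\im u<0$, and its boundary value on $\R$ is the distribution $\wh f$. A holomorphic function is determined by its boundary value on an interval. So \eqref{eq:Mordell} holds for $-\varrho<\im u<0$, where $\wh E$ is holomorphic. Since $\wh N$ is holomorphic for $-2\varrho<\im u<0$, the formula $\wh E=-\wh N/L$ continues $\wh E$ meromorphically to this wider strip.

\begin{lemma}[existence of a pole]
\label{lem:pole}
Every positive solution of \eqref{eq:zeros} is at least $\varrho$; in particular $\varrho\le\lambda_*$. The function $\wh E$ has a pole $u=-\ii\lambda$ with $\re\lambda=\varrho$. Either $\re\lambda<2c$, or $\lambda=\lambda_*$.
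\end{lemma}

\begin{proof}
If $0<\lambda<\varrho$ solved \eqref{eq:zeros}, then \eqref{eq:Mordell} would give $\wh N(-\ii\lambda)=0$. But $\wh N(-\ii\lambda)=\int N(x)e^{-2\pi\lambda x}dx$ is positive. This proves the first assertion.

Suppose that $\wh E$ has no pole on the line $\im u=-\varrho$. Choose $0<y_1<\varrho<y_2<2\varrho$, with $y_2-y_1<\frac12$, such that every zero of $L$ in the strip $-y_2\le\im u\le-y_1$ lies on that line. We may also assume that $c\notin[y_1,y_2]$ unless $c=\varrho$. Then $\wh E$ is holomorphic on the closed strip. For $u=t-\ii c+\ii s$ we have
\[
L(u)=1+e^{\pi\ii(t^2+c^2-s^2)}\,e^{-2\pi ts}.
\]
So $1/L$ is bounded on the two boundary lines. It is also bounded on the vertical segments of the strip with $t^2+c^2\in2\Z$ and $|t|$ large: if $c=\varrho$ the second term has positive real part there, and otherwise $s$ is bounded away from $0$.

The function $\wh N$ is bounded on the strip and square integrable on $\im u=-y_2$. Hence, on that line, $\wh E$ is the transform of a function $E_1$ with $e^{-2\pi y_2x}E_1\in L^2$. For every translate $g$ of $e^{-\pi x^2}$, Plancherel's theorem and Cauchy's theorem give
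\[
\int Eg=\int_{\im u=-y_1}\wh E\,\check g\,du=\int_{\im u=-y_2}\wh E\,\check g\,du=\int E_1g .
\]
So $E=E_1$, contrary to the definition of $\varrho$. Thus there is a pole $-\ii\lambda$ on the line. It is a zero of $L$ with $\re\lambda\le\lambda_*$, which gives the last assertion.
\end{proof}

\subsection{The difference equation}

Fix $\lambda$ as in Lem.~\ref{lem:pole}.

\begin{proposition}
\label{prop:difference}
The function $\varphi$ extends meromorphically to $\C$ and satisfies \eqref{eq:difference}. It is holomorphic for $\im x<c$, and is $O(e^{C|x|})$ on the strip $-\re\lambda\le\im x\le0$.
\end{proposition}

\begin{proof}
Let $g$ be a real translate of one of the Gaussians $g_n(x)=\sqrt n\,e^{-\pi nx^2}$. We apply \eqref{eq:basic} to $h=\varphi g$, which is a Schwartz function by Prop.~\ref{prop:analytic}. For this choice, $a_h(u)=\int\varphi(x)g(x-u)\,dx$ and $\check h(u)$ are entire. Substituting $\varphi=1+E$ in \eqref{eq:basic}, and using $a_h(0)=\check h(0)$, we get
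\begin{equation}
\label{eq:linearized}
\big(a_h(u)-\check h(0)-G(u)\check h(u)\big)\,\wh E(u)=\big(E\cdot(K_h*E)\big)^{\wedge}(u).
\end{equation}
Up to a factor of modulus one, $K_h$ is the Fourier transform of $h/G$. This function is holomorphic in a strip and has Gaussian decay there, so $K_h$ decays exponentially. Therefore $K_h*E$ is bounded and decays exponentially at $-\infty$. It follows that the right side of \eqref{eq:linearized} is holomorphic for $-\varrho-\delta<\im u<0$, for some $\delta>0$, and that \eqref{eq:linearized} holds in this strip. So the first factor on the left vanishes at the pole $u=-\ii\lambda$. Letting $g$ vary, we can write this as
\[
(\varphi*g_n)(x-\ii\lambda)=(\widetilde\varphi*g_n)(x),\qquad\text{where}\quad\widetilde\varphi(x)=\big(1+e^{2\pi\lambda(x-\ii\lambda/2)}\big)\varphi(x).
\]
Both sides are entire functions of $x$.

Let $0<c'<c$. On $|\im x|\le c'$, the functions $\varphi*g_n$ and $\widetilde\varphi*g_n$ converge to $\varphi$ and $\widetilde\varphi$, and they are $O(e^{C|x|})$ uniformly in $n$. So $\varphi*g_n$ obeys such a bound on both edges of the strip $-\re\lambda-c'\le\im x\le c'$. Each $\varphi*g_n$ is bounded on this strip. Divide it by $\cosh^m(\eta x)$, with $\eta$ small and $m$ large, and apply the maximum principle. We obtain a bound $O(e^{C|x|})$ on the whole strip, uniform in $n$. By Vitali's theorem, $\varphi$ extends holomorphically to the interior of this strip, with the same bound, and $\varphi(x-\ii\lambda)=\widetilde\varphi(x)$. This is \eqref{eq:difference}. It continues $\varphi$ holomorphically downward and meromorphically upward.
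\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(2)}

The quotient $\Theta=\varphi/\Phi_\lambda$ is meromorphic with period $\ii\lambda$. So it is a meromorphic function of $w=e^{2\pi x/\lambda}\in\C^\times$. In the period strip $-\re\lambda\le\im x\le0$, it has finitely many poles and is $O(e^{C|x|})$ at both ends, by Propositions \ref{prop:Faddeev} and \ref{prop:difference}. Hence $\Theta$ is a rational function of $w$. Letting $x\to-\infty$ shows that it equals $1$ at $w=0$.

The strip $\Sigma=\{|\im x|\le\frac12\re\lambda\}$ is also a period strip, and $\Phi_\lambda$ has neither zeros nor poles in it. So the zeros and poles of $\Theta$ in $\C^\times$ are those of $\varphi$ in $\Sigma$.

\vs

\noindent\emph{Case 1: $\re\lambda<2c$.} By Prop.~\ref{prop:analytic}, $\varphi$ has no zeros or poles in $\Sigma$. Hence $\Theta=1$ and $\varphi=\Phi_\lambda$. Since $|\varphi|=1$ on $\R$, Prop.~\ref{prop:Faddeev}(3) gives $\Phi_\lambda=\Phi_{\bar\lambda}$. Comparing the lowest poles, we see that $\lambda+\lambda^{-1}$ is real. So $\lambda>0$ or $|\lambda|=1$.

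\vs

\noindent\emph{Case 2: $\lambda=\lambda_*=\varrho$.} Here $\lambda>1$ and $c=\frac12(\lambda-\lambda^{-1})$. Let $x_0\in\Sigma$ be a pole of $\varphi$. Then $c\le\im x_0\le\lambda/2$, and $\varphi$ is regular at $x_0-\ii\lambda$. By \eqref{eq:difference}, the pole is simple and $1+e^{2\pi\lambda(x_0-\ii\lambda/2)}=0$. So $x_0=\ii\lambda/2-\ii k/2\lambda$ with $k$ odd, and the bounds on $\im x_0$ force $k=1$, that is, $x_0=\ii c$.

Since $\varphi(x)\ol{\varphi(\bar x)}=1$, the zeros of $\varphi$ are the conjugates of its poles. Put $\zeta=e^{\pi\ii/\lambda^2}$. The points $\pm\ii c$ correspond to $w=-\zeta^{\mp1}$. So either $\Theta=1$, in which case $\varphi=\Phi_\lambda$ is on our list, or $\Theta$ is the function $\Theta_\lambda$ of \eqref{eq:Theta}.

In the latter case, \eqref{eq:first_term} gives
\[
E(x)=\Big(\frac1{\zeta^{-1}-\zeta}+(\zeta^{-1}-\zeta)\Big)\,w+o(w)\qquad(x\to-\infty).
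\]
But $\varrho=\lambda>\lambda^{-1}$, so $E=o(w)$ by Lem.~\ref{lem:decay}. Hence $(\zeta^{-1}-\zeta)^2=-1$, that is,
\[
4\sin^2(\pi/\lambda^2)=1 .
\]
As $\lambda>1$, this leaves $\lambda^2=6$ and $\lambda^2=6/5$. If $\lambda^2=6$, then $c=5/\sqrt{24}>1$. In that case $c-\sqrt{c^2-1}$ is a positive solution of \eqref{eq:zeros} smaller than $\varrho$, contrary to Lem.~\ref{lem:pole}. So $\lambda^2=6/5$, and $\varphi=\Phi_\lambda\Theta_\lambda=\ico$.

\vs

Finally we undo the normalization of Lem.~\ref{lem:normalization}. The original solution is $a\,\Phi(\pm x)$ for some constant $a$, and \eqref{eq:pentagon} gives $a=\sigma^{-1}$. \qed

\section{Representations of quantum cluster varieties}

We now prove Thm.~\ref{thm:intertwiners}, using the signed decomposition of the intertwiners from \cite{K16}. For a sign $\epsilon$ put
\[
\bK_k^{\epsilon}=\varphi(\epsilon\bx_k)^{-\epsilon}\,\varphi(\epsilon\tx_k)^{\epsilon}\,\bL_k^\epsilon,
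\]
so that $\bK^+_k=\bK^\varphi_k$. We need three facts from \cite[\S4.2--4.5]{K16}. They concern only the linear parts, and do not involve $\varphi$.
\begin{enumerate}
\item[(L1)] $\bL_k^-=G(\bx_k)^{-1}G(\tx_k)\,\bL_k^+$.
\item[(L2)] Conjugation by $\bL_k^\epsilon$ takes the operator $\bx'_k$ of the mutated seed to $-\bx_k$, and takes $\bx_i'$ to $\bx_i+[\epsilon\,\varepsilon_{ik}]_+\bx_k$ for $i\ne k$. The same holds for the operators $\tx_i$.
\item[(L3)] Along each of the relations, the linear parts and the relabeling multiply to the identity if the signs are chosen as follows: opposite signs for (S1); $(+,+,-,-)$ if $\varepsilon_{ij}=0$; $(+,+,-,-,-)$ if $\varepsilon_{ij}=1$; and $(+,+,+,-,-)$ if $\varepsilon_{ij}=-1$.
\end{enumerate}

\subsection{The involution relation}

Let $\theta(x)=\varphi(x)\varphi(-x)/G(x)$. By (L1), $\bK_k^+=\theta(\bx_k)^{-1}\theta(\tx_k)\,\bK_k^-$. By (L2) and (L3), $\bK_k^-\bK_k^+={\rm Id}$, where the second factor belongs to the mutated seed. Hence
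\[
\bK^\varphi_k\,\bK^\varphi_k=\theta(\bx_k)^{-1}\,\theta(\tx_k).
\]
If $\theta$ is constant, as it is for all the functions in Thm.~\ref{thm:main}(2), then (S1) holds exactly and $\bK_k^+=\bK_k^-$.

Conversely, suppose that (S1) holds up to a constant at a vertex $k$ whose row in $\varepsilon$ is non-zero. The commuting operators $\bx_k$ and $\tx_k$ are then linearly independent, so their joint spectral measure is equivalent to Lebesgue measure on $\R^2$. Hence $\theta$ is constant. In particular $\varphi$ is not constant.

\subsection{The rank two relations}

Assume that $\theta$ is constant. Then each factor $\bK^\varphi_k$ may be written with the sign prescribed by (L3). We move all linear parts to the right by (L2), where they cancel. If $\varepsilon_{ij}=0$, the remaining factors commute and cancel in pairs. If $\varepsilon_{ij}=1$, the remaining operator is the product of the two commuting unitaries
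\begin{align*}
&\varphi(\bx_i)^{-1}\,\varphi(\bx_j)^{-1}\,\varphi(\bx_i)\,\varphi(\bx_i+\bx_j)\,\varphi(\bx_j),\\
&\varphi(\tx_i)\,\varphi(\tx_j)\,\varphi(\tx_i)^{-1}\,\varphi(\tx_i+\tx_j)^{-1}\,\varphi(\tx_j)^{-1}.
\end{align*}
By the Stone--von Neumann theorem, $(\bx_j,\bx_i)$ and $(\tx_i,\tx_j)$ are copies of $(\bp,\bq)$ acting on different tensor factors. So the product is a scalar if and only if both unitaries are scalars, which happens if and only if $\varphi$ solves \eqref{eq:pentagon}. The two scalars are then $\sigma^{-1}$ and $\sigma$, and their product is $1$. If $\varepsilon_{ij}=-1$, the two unitaries are
\begin{align*}
&\varphi(\bx_i)^{-1}\,\varphi(\bx_i+\bx_j)^{-1}\,\varphi(\bx_j)^{-1}\,\varphi(\bx_i)\,\varphi(\bx_j),\\
&\varphi(\tx_i)\,\varphi(\tx_i+\tx_j)\,\varphi(\tx_j)\,\varphi(\tx_i)^{-1}\,\varphi(\tx_j)^{-1},
\end{align*}
and the conclusion is the same. The relations involving only relabelings, or a relabeling and one mutation, hold for every $\varphi$.

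Part (1) of Thm.~\ref{thm:intertwiners} now follows from Prop.~\ref{prop:Faddeev}(5) and Thm.~\ref{thm:main}(1). Under the hypothesis of part (2), we have shown that $\varphi$ is a non-constant tame solution of the pentagon equation, so Thm.~\ref{thm:main}(2) applies. \qed

\section{Further research}

Tameness is used only in Lem.~\ref{lem:normalization}. We do not know whether every measurable solution of the pentagon equation is tame. Nor have we treated skew-symmetrizable seeds, for which one would ask whether $\ico$ has partners in the hexagon and octagon identities of \cite{K16}.

\vs

The three difference equations of $\ico$ correspond to the Planck constants $\lambda^2=6/5$, $10/3$ and $15/2$. The pairwise products of the three steps are the integers $2$, $3$ and $5$, so the three quantum tori generated by the $e^{2\pi\lambda\bx_i}$ commute with one another algebraically. It would be interesting to develop the analogue of the Fock--Goncharov Schwartz space for this modular triple, and the associated modular functor. Since $\ico$ is holomorphic in a strip and satisfies the five-term integral \eqref{eq:five_term}, one may also try to use it in the construction of \cite{AK14a} to obtain invariants of $3$-manifolds. Finally, the same classification problem can be posed on $\R\times\Z/N\Z$, where the other Kleinian singularities are natural candidates for exceptional solutions.

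\end{document}
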